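# Holomorphic curves and closed characteristics near rational Hamiltonian three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prasad constructed $\omega$-finite holomorphic curves over energy levels of closed symplectic manifolds, assuming a non-zero Gromov–Witten invariant or topological conditions on the ambient four-manifold. For three-dimensional levels we remove the ambient manifold. Such curves exist whenever $[\omega]$ is a non-zero multiple of a non-zero rational class, or $\omega$ is exact with non-zero helicity. The same argument shows that in every exact or rational symplectic four-manifold, almost every level of a proper Hamiltonian carries a closed characteristic. This proves the almost-existence part of a conjecture of Fish and Hofer.

## 1. Introduction

Let $M$ be a closed connected three-manifold. A *framed Hamiltonian structure* is a one-form $\lambda$ and a closed two-form $\omega$ with $\lambda\wedge\omega$ nowhere zero. We orient $M$ by $\lambda\wedge\omega$. The vector field $X$ is defined by $\lambda(X)=1$ and $\iota_X\omega=0$. Its closed orbits are the *closed characteristics*.

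An almost complex structure $J$ on $\mathbb R_t\times M$ is *adapted* if it is translation invariant, $J\partial_t=X$, and $J$ restricts to an $\omega$-compatible complex structure on $\ker\lambda$. A $J$-holomorphic curve $u:\Sigma\to\mathbb R\times M$ is *$\omega$-finite* [P1] if it is proper, its image has finitely many components, $u(\partial\Sigma)$ is bounded, $\Sigma$ has a non-compact component, and $\int u^*\omega<\infty$.

Call a real cohomology class *rational* if it is a real multiple of a class with rational coefficients. The zero class is rational, and so is every class in $H^2(M;\mathbb R)$ if $b_1(M)\le1$. If $\omega=d\nu$, the *helicity* is $\operatorname{Hel}(\omega)=\int_M\nu\wedge\omega$.

### Previous results

Fish and Hofer [FH1] constructed $\omega$-finite curves over hypersurfaces in $\mathbb R^4$ and over the negative ends of certain exact cobordisms. Prasad constructed them over a level $M=\partial W_-$ of a closed symplectic manifold $(W,\Omega)$ in two cases:

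- a Gromov–Witten invariant with constraints on both sides of $M$ is non-zero [P1, Theorem 1.3];
- $\dim W=4$, $b_2^+(W)>1$, $c_1(W)^2\ne0$, $c_1(W_-)\neq0$, and $\Omega|_{W_-}$ is exact [P1, Theorem 1.4].

His later work [P2] gives finer dynamical results in $\mathbb R^4$. Several of them extend to manifolds that embed in a closed rational symplectic four-manifold with $b_2^+=1$.

Almost existence of closed characteristics in $\mathbb R^{2n}$ is due to Hofer–Zehnder [HZ] and Struwe [S]. Its extensions, such as [HV, MS, FH2, P2], assume a finite capacity or a supply of holomorphic curves. Fish and Hofer conjectured that it holds for every symplectic form on $[-1,1]\times S^3$ [FH1, Conjecture 1(1)].

Without an ambient manifold, closed orbits are known for contact forms [T1] and for stable Hamiltonian structures on manifolds other than torus bundles [HT]. Cardona, Edtmair and Prasad [CEP] obtain equidistributed closed orbits near rational *stable* hypersurfaces. For general exact $\omega$ with non-zero helicity, the Seiberg–Witten equations have produced invariant measures [T3, EPT]. They produce closed orbits there only under an assumed energy bound.

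### New results

**Theorem A.** *Let $(\lambda,\omega)$ be a framed Hamiltonian structure on $M$. Assume one of the following:*

- **(R)** *$[\omega]$ is rational and non-zero;*
- **(E)** *$\omega$ is exact and $\operatorname{Hel}(\omega)\neq0$.*

*Then for every adapted $J$ there is an $\omega$-finite $J$-holomorphic curve in $\mathbb R\times M$ with connected domain.*

**Theorem B.** *Let $I$ be an interval and $\Omega$ a symplectic form on $I\times M$ with rational cohomology class. Then $\{s\}\times M$ carries a closed characteristic for almost every $s\in I$.*

**Corollary C.**

1. *The boundary of every compact exact symplectic four-manifold carries an $\omega$-finite curve, for every framing and every adapted $J$.*
2. *For every symplectic form on $[-1,1]\times S^3$, almost every level carries a closed characteristic.*
3. *If $(W,\Omega)$ is a symplectic four-manifold with $[\Omega]$ rational and $H:W\to\mathbb R$ is smooth and proper, then $H^{-1}(s)$ carries a closed characteristic for almost every $s\in H(W)$.*
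4. *On any closed three-manifold with a volume form, the fields having a closed orbit are $C^\infty$-dense among nowhere-zero volume-preserving vector fields.*

Part 1 is [P1, Theorem 1.4] without the closed manifold $W$ and without the conditions on $b_2^+$, $c_1(W)^2$ and $c_1(W_-)$. Part 2 is [FH1, Conjecture 1(1)].

Rationality cannot be dropped. A linear flow on $T^3$ with rationally independent frequencies is uniquely ergodic, so it has no $\omega$-finite curve by [P1, Proposition 1.5]. Its product neighbourhood has no closed characteristics [Z].

Theorem A does not treat higher dimensions or zero helicity. The curves of [FH1, P1] are also shown there to have finite topology, which I do not claim for mine.

### The idea

We use Taubes's Seiberg–Witten equations with large parameter $r$, for the forms $\omega_s$ on nearby levels. A Floer class has a normalized min-max value $c(r,s)$, and the main task is to bound it as $r\to\infty$. Taubes [T1] does this in the contact case, where the action controls the energy.

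In general it does not, but $\partial_sc$ does. Estimates like Taubes's then give, in effect,
$$|\partial_rc|\le Cr^{-1-\delta}(\partial_sc+C)$$
for some $\delta>0$. We integrate this inequality along the curves $s=\text{const}\pm Cr^{-\delta}$. Letting the level move with $r$ is the new step. The use of a derivative in $s$ is in the spirit of Struwe's monotonicity trick [S].

## 2. The equations and their estimates

### Data

Fix $(\lambda,\omega)$ satisfying (R) or (E), and an adapted $J$. Fix a smooth family of one-forms $\theta_s$, for $s$ near $0$, and put
$$\lambda_s=\partial_s\theta_s,\qquad \omega_s=\omega+d\theta_s .$$
We require $\theta_0=0$ and $\lambda_0=\lambda$. For Theorem A, take $\theta_s=s\lambda$.

Replacing $(\lambda,\theta_s,t)$ by $(-\lambda,\theta_{-s},-t)$ reverses the orientation of $M$ and keeps $J$ adapted. So in case (E) we assume $\operatorname{Hel}(\omega)>0$.

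Give $M$ the metric $\lambda\otimes\lambda+\omega(\cdot,J\cdot)$, so that $*\omega=\lambda$. Give $\mathbb R\times M$ the product metric. Write $\omega_\theta=\omega+d\theta$. Let $\mathcal U$ be a $C^4$-ball of smooth one-forms around $0$, so small that $\frac12\le|\omega_\theta|\le2$ for $\theta\in\mathcal U$. In case (E) we also require $\operatorname{Hel}(\omega_\theta)\ge\frac12\operatorname{Hel}(\omega)$.

Choose a spin$^c$ structure $\mathfrak s$ and a spin$^c$ connection $B_0$ whose determinant has curvature $-2ir_0\omega$. Thus $\pi c_1(\mathfrak s)=r_0[\omega]$ in real cohomology. In case (E) take $r_0=0$. In case (R) take $r_0>0$ large, as specified in §3. This is possible because $M$ is spin and $[\omega]$ is rational.

Constants $C,C_0,C_1,\dots$ depend only on these data. They never depend on $r$, on a configuration, or on the Floer class chosen later. Unlabelled norms $\|\cdot\|$ are $L^2(M)$ norms.

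### The functional

Let $\rho$ be Clifford multiplication with the conventions of [KM], and put $\sigma=-i\rho$. On an oriented orthonormal frame, $\sigma$ is given by the Pauli matrices.

A configuration is a pair $x=(b,\Psi)$. Here $b$ is a real one-form, standing for the connection $B_0-ib$, and $\Psi$ is a spinor. Define a one-form $\tau=\tau(\Psi)$ by $\langle\tau,v\rangle=\frac12\langle\sigma(v)\Psi,\Psi\rangle$. Then
$$\sigma(\tau)\Psi=\tfrac12|\Psi|^2\Psi,\qquad D_b=D_0+\sigma(b),\qquad D_b^2=\nabla^*\nabla+\mathcal R-\sigma(*db),$$
where $D_b$ is the Dirac operator and $\mathcal R$ is a fixed endomorphism.

For $q=(r,\theta)\in\mathcal P:=[1,\infty)\times\mathcal U$, define
$$cs=\tfrac12\int b\wedge db,\qquad \mathcal D=\tfrac12\int\langle D_b\Psi,\Psi\rangle,$$
$$\mathcal L_q=cs+\mathcal D-r\int b\wedge\omega_\theta,\qquad \mathcal A_q=-\mathcal L_q/r .$$
The Chern–Simons–Dirac functional of [KM] is $CS+\mathcal D$, where
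$$CS=cs+r_0\int b\wedge\omega .$$
So $\mathcal L_q$ is its perturbation by a closed two-form. The perturbation is exact in case (E). In case (R) it is negatively monotone, since the periods of $\mathcal L_q$ are $-r/r_0$ times those of $CS$.

The gradient of $\mathcal L_q$ is $G=(*db-r{*\omega_\theta}+\tau,\ D_b\Psi)$. Put
$$\gamma=\frac{\|G\|^2}{r},\qquad E=1+\frac{\|\nabla\Psi\|^2+\|db\|^2+\|\tau-r{*\omega_\theta}\|^2}{r},\qquad P_s=\int\lambda_s\wedge db .$$
When $\|G\|^2$ is expanded using the formula for $D_b^2$, the terms $\langle *db,\tau\rangle$ cancel. This gives
$$\gamma=E-1+r^{-1}\int\langle\mathcal R\Psi,\Psi\rangle-2\int *\omega_\theta\wedge db. \tag{1}$$

For fixed $r$ and a smooth path $\theta(t)$ in $\mathcal U$, we study the equation
$$\dot x=-G_{r,\theta(t)}(x),\qquad t\in\mathbb R. \tag{2}$$
Critical points are constant solutions for constant $\theta$.

**Lemma 1.** *Every smooth solution of (2) satisfies $|\Psi|^2\le C_*r$.*

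*Proof.* Differentiate $\dot\Psi=-D_b\Psi$ and use $\dot b+*db=r{*\omega_\theta}-\tau$. On $\mathbb R\times M$ we obtain
$$\nabla^*\nabla\Psi+\mathcal R\Psi+\tfrac12|\Psi|^2\Psi-r\sigma(*\omega_\theta)\Psi=0. \tag{3}$$
So $\phi=|\Psi|^2$ satisfies $d^*d\phi+\phi^2\le Cr\phi$. Let $\chi(t)$ be any translate of a fixed bump function. At a positive maximum of $\chi^2\phi$ we have $0\le\chi^2(Cr\phi-\phi^2)+C\phi$. Hence $\chi^2\phi\le Cr$. ∎

### The vorticity

Put $h=|\omega_\theta|$ and $v=*\omega_\theta/h$. Split the spinor bundle as $L\oplus L'$, the $+1$ and $-1$ eigenbundles of $\sigma(v)$. Write
$$\Psi=\sqrt{2rh}\,(\alpha,\beta),\qquad w=1-|\alpha|^2 .$$
The component of $r{*\omega_\theta}-\tau$ along $v$ is $rh(w+|\beta|^2)$. The orthogonal component has norm $2rh|\alpha||\beta|$. Therefore
$$|\tau-r{*\omega_\theta}|^2=r^2h^2\big(w^2+2(1+|\alpha|^2)|\beta|^2+|\beta|^4\big). \tag{4}$$

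Give $L$ and $L'$ the projected connections. The curvature of $L$ is $-iF$ with $F=db+\kappa$, where $\kappa$ is independent of $x$ and $r$, and $|\kappa|\le C$. Define
$$j=\operatorname{Im}(\bar\alpha\nabla\alpha),\qquad V=F+dj=wF+\operatorname{Im}(\overline{\nabla\alpha}\wedge\nabla\alpha). \tag{5}$$
The two-form $V$ is closed and represents $2\pi c_1(L)$.

**Lemma 2.** *There are $\varepsilon>0$ and $C_0$ such that every configuration with $|\Psi|^2\le C_*r$ satisfies the following.*

- (a) $\int\big(|\nabla\alpha|^2+|\nabla\beta|^2+rw^2+r|\beta|^2+r^{-1}|F|^2+|V|\big)\le CE$.
- (b) $|cs|\le Cr^{3/4}E^{5/4}$.
- (c) *If $\theta=\theta_s$ and $|s|,|s'|\le2\varepsilon$, then* $E\le2\gamma+4(P_{s'}+C_0)$.

*Proof.* We have $|\alpha|,|\beta|\le C$ and $|\nabla\alpha|+|\nabla\beta|\le C(1+r^{-1/2}|\nabla\Psi|)$. Together with (4) and (5), this gives (a).

Next, $db=V-dj-\kappa$, with $\|V\|_{L^1}\le CE$ and $\|j\|\le C\sqrt E$. Since $H^2\subset C^0$ in dimension three,
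$$\|db\|_{H^{-2}}\le CE. \tag{6}$$
The quantity $cs$ depends only on the coexact part of $b$. Interpolation therefore gives
$$|cs|\le C\|db\|_{H^{-1/2}}^2\le C\|db\|^{3/2}\|db\|_{H^{-2}}^{1/2}\le C(rE)^{3/4}E^{1/2}.$$
This is (b).

Since $*\omega_0=\lambda_0$, we have $\|{*\omega_s}-\lambda_{s'}\|_{H^2}\le C\varepsilon$. By (1) and (6),
$$E\le\gamma+C+2P_{s'}+C\varepsilon E.$$
Choose $\varepsilon$ so that $C\varepsilon\le\frac12$ and $\theta_s\in\mathcal U$ for $|s|\le2\varepsilon$. This gives (c). ∎

We fix this $\varepsilon$ from now on.

## 3. Min-max values

### Input from monopole Floer homology

We use the complex $\widehat C_*$ of Kronheimer and Mrowka [KM], defined after a small generic abstract perturbation of $\mathcal L_q$. Its generators are the irreducible critical points and the boundary-unstable reducible ones. In case (R) there are no reducibles, since $db=r\omega_\theta$ has no solution.

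We divide only by the group $\mathcal G^0$ of gauge transformations $g$ with $[g]\cup[\omega]=0$. Then $\mathcal A_q$ is real-valued, and the complex is $\mathbb Z$-graded with finitely many generators in each degree. In case (R) this simply unrolls the usual cyclic grading. Over a compact set of parameters, the critical points with bounded $\mathcal A_q$ are compact modulo $\mathcal G^0$.

We need two non-vanishing results.

- In case (E), the homology is non-zero in arbitrarily negative degrees [KM, Corollary 35.1.3].
- In case (R), the homology is non-zero when $r_0$ is large.

The second is obtained as in [LT, Corollary 1.5]. For every non-torsion $\mathfrak s$ on every closed three-manifold, the group $\overline{HM}_*(M,\mathfrak s,c_b)$ with balanced perturbation is non-zero ([CPZ, Theorem 4.1]; see also [CPPZ, §2.1]). The other two groups in its long exact sequence are isomorphic to the group with exact perturbation and the group with negatively monotone perturbation [KM, §§31.1, 31.5]. The former vanishes for all but finitely many $\mathfrak s$ [KM, Proposition 3.1.1]. So the latter is non-zero for large $r_0$.

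In case (R) we also take $r_0$ so large that $c_1(L)\neq0$ in real cohomology. This is possible because $c_1(\mathfrak s)-2c_1(L)$ is, up to sign, the Euler class of $\ker\lambda$.

Continuation maps identify the homologies for different $q\in\mathcal P$. We record the relevant energy estimate, because in case (R) the period class varies with $r$. Along a solution of $\dot x=-G_{q(t)}(x)$,
$$\frac{d}{dt}\mathcal A_{q(t)}(x)=\gamma+\frac{\dot r}{r^2}(cs+\mathcal D)+\int\dot\theta\wedge db. \tag{7}$$
For $r$ in a bounded range, (1) and $|\tau|=\frac12|\Psi|^2$ bound $\|db\|^2+\|\Psi\|^2+\|D_b\Psi\|^2$ by a multiple of $1+\gamma$. The last two terms of (7) are thus at most a multiple of $(|\dot r|+\|\dot\theta\|)(1+\gamma)$. For slowly traversed paths this gives the energy bound needed to define continuation maps and their chain homotopies. It also shows that they lower $\mathcal A$ by at most a multiple of the length of the path.

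Fix a non-zero homology class $\zeta$ of degree $k$. Define $c(q)$ as the limit, as the abstract perturbation tends to zero, of
$$\max_{\text{cycles }z\text{ representing }\zeta}\ \ \min_{\text{generators }x\text{ of }z}\ \mathcal A_q(x).$$
This is the usual min-max construction; compare [T1, CPZ]. The continuation estimates show that the limit exists and that $c$ is continuous.

**Lemma 3.** *Fix $r$, and let $\theta(t)$ equal $\theta_\pm$ for $\pm t\gg0$. Then (2) has a solution with $\mathcal A\ge c(r,\theta_-)$ for $t\ll0$ and $\mathcal A\le c(r,\theta_+)$ for $t\gg0$.*

*Proof.* Work first with a small abstract perturbation. Apply the continuation map to an optimal cycle at $\theta_-$. The image represents $\zeta$, so it contains a generator whose action is at most the min-max value at $\theta_+$. A broken trajectory joins some generator of the first cycle to this generator. Since $\mathcal A$ does not decrease along the translation-invariant pieces, the continuation piece satisfies the two inequalities.

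Now let the perturbation tend to zero. The energies are bounded, so the local compactness theorem [KM, §§5.1, 10.7] gives a limiting solution with the required properties. ∎

### Carriers

We use two results of Taubes [T2, Theorem 2 and Proposition 2.2]. Suppose $|db|\le Cr$ and $|\nabla db|\le Cr^{3/2}$. Then:

- The complex spectral flow from $D_0$ to $D_b$ is $CS(b)/4\pi^2+O(r^p)$ for a fixed $p<2$. We may assume $p\ge3/2$.
- $D_b$ has $O(r^{3/2})$ eigenvalues of absolute value $O(r^{1/2})$.

**Lemma 4.** *There is a constant $C_1$ such that for every $q\in\mathcal P$, some critical point $x$ of $\mathcal L_q$ satisfies $\mathcal A_q(x)=c(q)$ and*
$$CS\le-2\pi^2k+C_1r^p, \tag{8}$$
$$CS\ge-2\pi^2k-C_1r^p\quad\text{or}\quad\Psi=0. \tag{9}$$

*Proof.* Let $x$ be a limit of degree $k$ generators realizing the min-max value, as the abstract perturbation tends to zero.

Lemma 1 and the equation $*db=r{*\omega_\theta}-\tau$ give $|db|\le Cr$. On balls of radius $r^{-1/2}$, rescaled to unit size, the curvature is therefore bounded. Elliptic estimates for $D_b\Psi=0$ in a local Coulomb gauge give $|\nabla\Psi|\le Cr$. Hence $|\nabla db|\le Cr^{3/2}$, and Taubes's results apply.

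Normalize the grading so that an irreducible generator has degree minus the spectral flow of the extended Hessian from $(0,0)$ to that generator. At $(b,0)$ this Hessian is the sum of a fixed operator on forms and $D_b$, viewed as a real operator. So its spectral flow from $(0,0)$ to $(b,0)$ is $CS/2\pi^2+O(r^p)$.

Passing from $(b,0)$ to $(b,\Psi)$ adds a zeroth-order term of norm $O(r^{1/2})$. By the eigenvalue count, this changes the spectral flow by $O(r^{3/2})$. The same count bounds the kernel at $x$, and hence the effect of a sufficiently small abstract perturbation. So if the generators are irreducible, $k=-CS/2\pi^2+O(r^p)$.

Boundary-unstable reducible generators over a given connection correspond to the negative Dirac eigenvalues. Their degrees descend in steps of two from $-CS/2\pi^2+O(r^p)$. If the generators are of this kind, then (8) holds and $\Psi=0$. ∎

Call any critical point with the properties in Lemma 4 a *carrier* at $q$. The set of pairs consisting of a parameter and a carrier is closed. It is compact modulo $\mathcal G^0$ over compact sets of parameters.

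For a path $q(y)=(r(y),\theta(y))$, write $\partial_y\mathcal A(x)$ for the derivative of $\mathcal A_{q(y)}(x)$ with $x$ fixed. At a critical point $\mathcal D=0$, so
$$\partial_y\mathcal A=\frac{r'}{r^2}\,cs+\int\theta'\wedge db. \tag{10}$$

**Lemma 5.** *Let $q:[0,1]\to\mathcal P$ be smooth and let $m$ be continuous. If $\partial_y\mathcal A\ge m(y)$ at every carrier at $q(y)$, for every $y$, then*
$$c(q(1))-c(q(0))\ge\int_0^1m .$$
*The same holds with both inequalities reversed.*

*Proof.* It suffices to prove the conclusion for each polynomial $\tilde m<m$. The Bernstein polynomials of $q$ have the same endpoints as $q$, lie in the convex set $\mathcal P$, and converge to $q$ together with their first derivatives. By compactness of carriers, those of high degree satisfy the hypothesis with $\tilde m$. So we may assume that $q$ and $m$ are polynomial.

Put $\Phi(y,x)=\mathcal A_{q(y)}(x)-\int_0^ym$. Modulo $\mathcal G^0$, all carriers lie in a compact subset of the Coulomb slice $d^*b=0$. In a Sobolev completion of this slice, the critical point equation is real-analytic in $(y,x)$ and Fredholm. By Lyapunov–Schmidt reduction, its solution set is locally an analytic subset of a finite-dimensional analytic manifold on which $y$ is a coordinate. So the carriers are covered by finitely many compact semianalytic sets, each consisting of pairs $(y,x)$ with $x$ critical and $\partial_y\Phi\ge0$.

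Decompose these sets into finitely many $C^1$ cells, cylindrically over the $y$-axis [DM]. Each cell lies over a point or over an open interval. In the second case its fibres are connected manifolds and it has a $C^1$ section. The fibres consist of critical points, so $\Phi$ is constant on each fibre. Differentiating along the section shows that the resulting function of $y$ has derivative $\partial_y\Phi\ge0$.

Thus, away from finitely many points, the continuous function $c(q(y))-\int_0^ym$ is locally a selection from finitely many continuous non-decreasing functions. It is therefore non-decreasing. The reversed statement is proved in the same way. ∎

## 4. The uniform bound

For $|s|\le2\varepsilon$ put
$$\bar{\mathcal A}=\mathcal A_{(r,\theta_s)}+C_0s,\qquad \bar c(r,s)=c(r,\theta_s)+C_0s .$$

**Proposition 6.** *There are a class $\zeta$ and numbers $A_\pm$ such that, for all large $r$,*
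$$A_-\le\bar c(r,-\varepsilon)\le\bar c(r,\varepsilon)\le A_+ .$$
*In case (E), $A_-$ can be prescribed arbitrarily large.*

*Proof.* In case (E) we consider only classes of degree $k\le0$. Every critical point satisfies $|db|\le Cr$, and hence $|cs|\le Cr^2$.

**Step 1.** We claim that carriers at $(r,\theta_s)$ satisfy
$$-K_1r^p\le cs\le K_2r^p, \tag{11}$$
with $K_1,K_2$ independent of $r$ and $s$. In case (E), we claim that $K_1$ is also independent of $\zeta$.

In case (E) we have $cs=CS$. The upper bound is (8). The lower bound follows from (9), because $k\le0$ and because a reducible critical point has $cs=\frac12r^2\operatorname{Hel}(\omega_s)>0$.

In case (R), apply Lemma 5 at fixed $s$, using (10) and $|cs|\le Cr^2$. This gives $c(r,\theta_s)=O(r)$. At a carrier,
$$\int b\wedge\omega=c(r,\theta_s)+\frac{cs}{r}-\int\theta_s\wedge db=O(r).$$
So $CS-cs=O(r)$. There are no reducibles, and (11) follows from (8) and (9).

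**Step 2.** Put $\delta=(2-p)/5>0$. Take the geometric mean of Lemma 2(b) and (11), with weights $\frac45$ and $\frac15$. Since $(r^{3/4}E^{5/4})^{4/5}r^{p/5}=r^{1-\delta}E$, carriers satisfy
$$-N_1r^{1-\delta}E\le cs\le N_2r^{1-\delta}E .$$
In case (E), $N_1$ is independent of $\zeta$. By (10) and Lemma 2(c), carriers therefore satisfy
$$-N_1r^{-1-\delta}E\le\partial_r\bar{\mathcal A}\le N_2r^{-1-\delta}E,\qquad \partial_s\bar{\mathcal A}=P_s+C_0\ge E/4. \tag{12}$$

Define
$$s_-(r)=-\varepsilon-\frac{4N_1}{\delta}r^{-\delta},\qquad s_+(r)=\varepsilon+\frac{4N_2}{\delta}r^{-\delta}.$$
Choose $r_1,r_2\ge1$ with $s_-(r_1)\ge-2\varepsilon$ and $s_+(r_2)\le2\varepsilon$. By (12), at carriers,
$$\partial_r\bar{\mathcal A}+s_-'\,\partial_s\bar{\mathcal A}\ge0,\qquad \partial_r\bar{\mathcal A}+s_+'\,\partial_s\bar{\mathcal A}\le0 .$$
Lemma 5 now gives three monotonicity statements:

- $\bar c(r,s)$ is non-decreasing in $s$;
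- $\bar c(r,s_-(r))$ is non-decreasing for $r\ge r_1$;
- $\bar c(r,s_+(r))$ is non-increasing for $r\ge r_2$.

For $r\ge\max(r_1,r_2)$ we conclude that
$$\bar c(r_1,-2\varepsilon)\le\bar c(r,-\varepsilon)\le\bar c(r,\varepsilon)\le\bar c(r_2,2\varepsilon).$$

**Step 3.** In case (E), $r_1$ can be chosen before $\zeta$, and as large as we like. Then choose $\zeta$ of such negative degree that the first alternative in (9) contradicts $|cs|\le Cr_1^2$ at $r=r_1$. Every carrier at $r=r_1$ is then reducible. Hence
$$\bar c(r_1,-2\varepsilon)=\tfrac12r_1\operatorname{Hel}(\omega_{-2\varepsilon})-2C_0\varepsilon\ge\tfrac14r_1\operatorname{Hel}(\omega)-2C_0\varepsilon .$$
This is arbitrarily large. ∎

A *profile* is a smooth function $s:\mathbb R\to[-\varepsilon,\varepsilon]$ that equals $\pm\varepsilon$ near $\pm\infty$ and satisfies $0\le\dot s\le1$ and $|\ddot s|\le1$.

**Corollary 7.** *For every large $r$ and every profile, equation (2) with $\theta(t)=\theta_{s(t)}$ has a solution such that*
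$$A_-\le\bar{\mathcal A}(t)\le A_+\ \text{ for all }t,\qquad \int_{\mathbb R}(\gamma+\dot sE)\,dt\le K:=4(A_+-A_-). \tag{13}$$

*Proof.* Take the solution from Lemma 3. By (7) and Lemmas 1 and 2(c),
$$\frac{d}{dt}\bar{\mathcal A}=\gamma+\dot s\,(P_s+C_0)\ge\frac\gamma2+\frac{\dot sE}{4}.$$
Integrate and apply Proposition 6. ∎

## 5. From solutions to holomorphic curves

Let $(e_1,e_2,e_3)$ be an oriented orthonormal frame on $M$, with $e_3$ dual to $*\omega_s/|\omega_s|$. Define $J_s$ by $J_s\partial_t=e_3$ and $J_se_1=e_2$. Then $J_0=J$. The form $\omega_s$ is non-negative on $J_s$-complex lines, and vanishes only on the line spanned by $\partial_t$ and $e_3$.

We use two results from geometric measure theory.

**Integrality** (Parise–Pigati–Stern [PPS], the liminf part of their $\Gamma$-convergence theorem). Consider a Hermitian line bundle over a closed oriented Riemannian manifold, with sections $a_n$ satisfying $|a_n|\le1$ and unitary connections of curvature $-iF_n$. Suppose $r_n\to\infty$ and
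$$\int|\nabla a_n|^2+r_n^{-1}|F_n|^2+r_n(1-|a_n|^2)^2$$
is bounded. Then a subsequence of $\frac1{2\pi}\big(F_n+d\operatorname{Im}(\bar a_n\nabla a_n)\big)$ converges as currents to an integral cycle of codimension two.

**Regularity** (Rivière–Tian [RT]; see also [DSS]). Consider a locally integral two-cycle in an almost complex four-manifold whose tangent planes are almost everywhere positively oriented complex lines. It equals $u_*[\Sigma]$ for a proper holomorphic map $u$ from a possibly disconnected Riemann surface, non-constant on each component. The local compatible symplectic forms assumed in [RT] always exist in dimension four [Le].

Now consider a solution of (2) for a profile $s(t)$. From here on we regard $L,\alpha,\beta,\nabla,F,j,V$ as objects on $\mathbb R\times M$. Formula (5) still holds, with
$$F=f+\kappa,\qquad f=db+dt\wedge\dot b,\qquad |\kappa|\le C,\qquad|\iota_{\partial_t}\kappa|\le C\dot s .$$
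We have $\|\dot b\|^2+\|\dot\Psi\|^2=r\gamma$ and $|\nabla_t\alpha|+|\nabla_t\beta|\le C(r^{-1/2}|\dot\Psi|+\dot s)$. So Lemma 2(a) gives
$$\int_{\{t\}\times M}\big(|\nabla\alpha|^2+|\nabla\beta|^2+rw^2+r|\beta|^2+r^{-1}|f|^2+|V|\big)\le C(E+\gamma), \tag{14}$$
$$\int_{\{t\}\times M}|\iota_{\partial_t}V|\le C(\sqrt\gamma+\dot s)\sqrt E. \tag{15}$$

The next proposition is a local form of Taubes's passage from Seiberg–Witten solutions to holomorphic curves [T4]. We prove it because the Hermitian form of $J_s$ need not be closed.

**Proposition 8.** *Let $x_n$ solve (2) with $r_n\to\infty$ and profiles $s_n$. Let $I$ be an open interval. Suppose that $s_n$ converges in $C^1_{\rm loc}(I)$ to a constant $s_*$, and that $E_n+\gamma_n$ is bounded in $L^1_{\rm loc}(I)$. Then, along a subsequence:*

- (i) *$j_n$ converges weakly in $L^2_{\rm loc}(I\times M)$ to a form $j_*$ with $|j_*|\le C$;*
- (ii) *$r_n^{-1}(cs+\mathcal D)(x_n(t))\to0$ as distributions on $I$;*
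- (iii) *the current $T(\eta)=\lim\frac1{2\pi}\int V_n\wedge\eta$ exists on $I\times M$, and equals $u_*[\Sigma]$ for a proper $J_{s_*}$-holomorphic map $u:\Sigma\to I\times M$ that is non-constant on each component. The surface $\Sigma$ may be empty.*

*Proof.* We drop the index $n$. All bounds and limits are local on $I\times M$. By (14), $w$ and $\beta$ tend to $0$ in $L^2$.

**Step 1: the component $\beta$.** The $L'$-component of (3) reads
$$\nabla^*\nabla\beta+\big(rh+\tfrac12|\Psi|^2\big)\beta=O(1+|\nabla\alpha|+|\nabla\beta|).$$
Pair it with $\chi^2\beta$, where $\chi$ is a cutoff function:
$$\int|\nabla(\chi\beta)|^2+rh\chi^2|\beta|^2\le\int|d\chi|^2|\beta|^2+C\int\chi^2|\beta|\,(1+|\nabla\alpha|+|\nabla\beta|).$$
The right side tends to $0$. So
$$\nabla\beta\to0\quad\text{and}\quad\sqrt r\,\beta\to0\quad\text{in }L^2. \tag{16}$$

The Dirac equation $\dot\Psi+D_b\Psi=0$ expresses $(\nabla_t+i\nabla_3)\alpha$ and $(\nabla_1+i\nabla_2)\alpha$ through $\nabla\beta$ and bounded terms. Thus, with respect to $J_{s(t)}$,
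$$|\bar\partial\alpha|\le C(1+|\nabla\beta|). \tag{17}$$

**Step 2: proof of (i).** The forms $\bar\alpha\nabla\alpha=-\frac12dw+ij$ are bounded in $L^2$, and $w\to0$. So a subsequence converges weakly to $ij_*$, where $j_*$ is the weak limit of $j$. By (16) and (17), the $(0,1)$-part of $j_*$ is bounded by $C$. Since $j_*$ is real, (i) follows.

**Step 3: proof of (ii).** We have $\mathcal D=-\frac14\frac d{dt}\|\Psi\|^2$. The function $r^{-1}\|\Psi\|^2$ converges in $L^1$ to the constant $2\int|\omega_{s_*}|$. So $\mathcal D/r\to0$ as distributions.

Next, $|cs|/r\le CE$ and
$$r^{-1}\Big|\frac d{dt}cs\Big|=r^{-1}\Big|\int\dot b\wedge db\Big|\le E+\gamma .$$
So $cs/r$ is bounded in $W^{1,1}$, and hence uniformly bounded. By Lemma 2(b), $|cs|/r\le Cr^{-1/4}E^{5/4}$, which tends to $0$ in measure. Therefore $cs/r\to0$ in $L^1$.

**Step 4: integrality.** The forms $V$ are bounded in $L^1$, so the limit $T$ exists along a subsequence. Put $a=2\alpha/(1+|\alpha|^2)$. Then
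$$|a|\le1,\qquad|\nabla a|\le C|\nabla\alpha|,\qquad 1-|a|^2\le C|w|,\qquad |\operatorname{Im}(\bar a\nabla a)-j|\le C|w||\nabla\alpha| .$$
The last expression tends to $0$ in $L^1$, so replacing $\alpha$ by $a$ does not change $T$.

Let $I'\subset I$ be a compact interval. Pull back $a$ and the connection to the double $S^1\times M$ of $I'\times M$ by the folding map. Smooth the two folds at a sufficiently small scale, depending on $n$. By (14) the energies remain bounded, and the line bundles are all isomorphic. The integrality theorem shows that $T$ is an integral cycle over the interior of $I'$.

**Step 5: positivity.** The closed forms $f/\sqrt r$ are bounded in $L^2$. They tend weakly to $0$, because $f=V-dj-\kappa$. Locally they therefore have primitives tending strongly to $0$ in $L^2$. Integration by parts gives $r^{-1}f\wedge f\to0$ as distributions. These four-forms are bounded in $L^1$, so
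$$r^{-1}f\wedge f\to0\quad\text{weakly as measures.} \tag{18}$$

Let $\eta$ be a compactly supported smooth two-form that is non-negative on $J_{s_*}$-complex lines. Transport it by bundle automorphisms that tend to the identity and conjugate the complex structures. This gives forms $\eta_n\to\eta$ uniformly, with the same support, that are non-negative on $J_{s_n(t)}$-complex lines.

Let $\Theta=dt\wedge v+*v$, and let $\chi\Theta$ be the component of $\eta_n$ along $\Theta$. Non-negativity means that the anti-self-dual part satisfies $|\eta_n^-|\le\sqrt2\,\chi$. The equation $\dot b+*db=r{*\omega_s}-\tau$ gives
$$f^+=\tfrac12rhw\,\Theta+O(r|\beta|).$$
Write $o(1)$ for terms tending to $0$ in $L^1$, and identify four-forms with functions. By (14) and (16), $r|w||\beta|$, $r|\beta|^2$ and $w\kappa$ are $o(1)$. So
$$\begin{aligned}
wF\wedge\eta_n&\ge\chi\big(rhw^2-\sqrt2\,|w||f^-|\big)+o(1)\\
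&\ge\chi\Big(\tfrac12rhw^2-\frac{|f^-|^2}{rh}\Big)+o(1)\\
&=\frac{\chi}{rh}\big(|f^+|^2-|f^-|^2\big)+o(1)=\frac{\chi}{rh}\,f\wedge f+o(1).
\end{aligned}$$
The function $\chi/h$ converges uniformly. By (18), the integral of the last expression tends to $0$.

For the other term of $V$, we have $\operatorname{Im}(\overline{\partial\alpha}\wedge\partial\alpha)\wedge\eta_n\ge0$. By (17),
$$\operatorname{Im}(\overline{\nabla\alpha}\wedge\nabla\alpha)\wedge\eta_n\ge-C|\eta_n||\nabla\alpha|(1+|\nabla\beta|).$$
Let $\phi$ be a weak $L^2$ limit of $|\nabla\alpha|$. Adding the two estimates and using (16), we obtain
$$T(\eta)\ge-C\int\phi\,|\eta| .$$

Apply this to $\psi\eta$ for functions $\psi\ge0$. The signed measure $\psi\mapsto T(\psi\eta)$ is bounded below by an absolutely continuous measure. It is also singular with respect to four-dimensional volume, because $T$ is rectifiable. So it is non-negative.

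Since $\eta$ was arbitrary, almost every tangent plane of $T$ is a positively oriented complex line. The regularity theorem gives (iii). ∎

**Lemma 9.** *The class $\zeta$ can be chosen so that the following holds. If the solutions in Proposition 8 satisfy (13), then $T$ is non-zero over every open subinterval of $I$.*

*Proof.* Let $\chi(t)\ge0$ be supported in the subinterval, with $\int\chi=1$.

In case (R), choose a closed one-form $\eta$ on $M$ with $([\eta]\cup c_1(L))[M]\neq0$. This number equals $\frac1{2\pi}\int_{\{t\}\times M}\eta\wedge V_n$ for all $t$ and $n$. So $T(\chi\,dt\wedge\eta)\ne0$.

In case (E), write $\omega=d\nu$ and $\nu_s=\nu+\theta_s$. On each slice,
$$A_-\le\bar{\mathcal A}=\int\nu_s\wedge V-\int\omega_s\wedge j-\int\nu_s\wedge\kappa-\frac{cs+\mathcal D}{r}+C_0s .$$
Integrate against $\chi$ and apply Proposition 8. This gives
$$A_-\le2\pi\,T(\chi\,dt\wedge\nu_{s_*})+C_2,$$
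with $C_2$ independent of $\zeta$. Choose $A_->C_2$ in Proposition 6. ∎

We fix such a $\zeta$.

**Lemma 10.** *Let $u:\Sigma\to I\times M$ be proper, non-constant and $J_s$-holomorphic, with $\Sigma$ connected and without boundary. If $\int u^*\omega_s=0$, then $u(\Sigma)=I\times\ell$ for a closed characteristic $\ell$ of $\omega_s$.*

*Proof.* The map $u$ is tangent to the span of $\partial_t$ and $e_3$. So it maps into one leaf $I\times\ell$, where $\ell$ is a characteristic. As a map to this Riemann surface it is holomorphic, non-constant and proper, hence onto. By properness, $u$ has finite area over compact subintervals of $I$. So $\ell$ has finite length and is closed. ∎

## 6. Proofs of the main results

### Proof of Theorem A

Choose profiles $s_n$ that all agree on $(-\infty,0]$, with $s_n=0$ on $[0,n]$. Take $r_n\to\infty$ and solutions $x_n$ from Corollary 7.

**Local energy bounds.** This step is an analogue of the exponential area bound of [FH1]. Put
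$$Q(t)=\int_{\{t\}\times M}\lambda\wedge V .$$
By Lemma 2(a), $|Q|\le CE$. Since $db=V-dj-\kappa$ on slices, $|P_0-Q|\le C\sqrt E$. Lemma 2(c) with $s'=0$ now gives
$$E\le C(1+\gamma+|Q|). \tag{19}$$
Since $V$ is closed, $\dot Q=\int d\lambda\wedge\iota_{\partial_t}V$. So by (14) and (19),
$$|\dot Q|\le C(1+\gamma+|Q|).$$

There is a fixed compact interval in $(-\infty,0]$ on which $\dot s_n$ has a fixed positive lower bound. By (13), it contains times $t_n$ at which $E_n$, and hence $Q_n$, is bounded independently of $n$. Also $\int\gamma_n\le K$. Gronwall's inequality bounds $Q_n$ on every compact interval, uniformly in $n$. By (19), $E_n+\gamma_n$ is bounded in $L^1_{\rm loc}(\mathbb R)$.

Apply Proposition 8 with $I=(0,\infty)$ and $s_*=0$. We obtain $T=u_*[\Sigma]$, where $u:\Sigma\to(0,\infty)\times M$ is proper and $J$-holomorphic. By Lemma 9, the function $t\circ u$ is unbounded above.

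**Finite $\omega$-energy.** Let $\chi:I\to[0,1]$ be smooth and compactly supported, with $\int|\chi'|\le2$. For large $n$ the profile vanishes on its support. There, $\kappa$ is pulled back from $M$, and (7) gives
$$\int_M\dot b\wedge\omega=\gamma+\frac d{dt}\frac{cs+\mathcal D}{r}.$$
Using $V=f+\kappa+dj$ and integrating by parts, we find
$$\int\chi\,V\wedge\omega=\int\chi\gamma\,dt-\int\chi'\,\frac{cs+\mathcal D}{r}\,dt-\int\chi'\,dt\wedge j\wedge\omega .$$
By (13) and Proposition 8, $2\pi T(\chi\omega)\le K+C$. Letting $\chi$ increase to $1$ shows that $\int u^*\omega<\infty$.

**A non-compact component.** Choose a regular value $t_0>0$ of $t\circ u$, and put $\Sigma_0=\{t\circ u\ge t_0\}$. This surface has compact boundary, and $u:\Sigma_0\to\mathbb R\times M$ is proper. Only finitely many of its components meet the boundary.

By Lemma 10, each closed component has positive $\omega$-energy. The periods of $\omega$ form a discrete group and the total energy is finite, so there are finitely many closed components.

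Hence $\Sigma_0$ has finitely many compact components. Since $t\circ u$ is unbounded, some component is non-compact. The restriction of $u$ to that component is $\omega$-finite. ∎

### Proof of Theorem B

Write $\Omega=\omega_s+ds\wedge\lambda_s$. Then $\partial_s\omega_s=d\lambda_s$, and $\lambda_s\wedge\omega_s$ is a volume form. The class $[\omega_s]$ is constant and rational. If it is zero, then
$$\frac d{ds}\operatorname{Hel}(\omega_s)=2\int\lambda_s\wedge\omega_s>0,$$
so the helicity vanishes on at most one level.

It therefore suffices to prove the theorem in some neighbourhood of each interior level satisfying (R) or (E). Call that level $s=0$. Put $\theta_s=\int_0^s\lambda_y\,dy$ and choose any adapted $J$. We are now in the setting of §2.

We use slowly varying profiles, in analogy with the adiabatic stretching of [FH2]. For large $n$, choose profiles with $s_n(t)=t/n$ for $|t|\le n\varepsilon/2$. Take $r_n\to\infty$ and solutions $x_n$ from Corollary 7. For $|y|<\varepsilon/4$ put
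$$e_n(y)=\int_{ny-1}^{ny+1}(E_n+n\gamma_n)\,dt .$$
By Fubini's theorem and (13), $\int e_n(y)\,dy\le2K$ for large $n$. By Fatou's lemma, $\liminf_ne_n(y)<\infty$ for almost every $y$.

Fix such a $y$. Pass to a subsequence on which $e_n(y)$ is bounded, and translate $x_n$ and $s_n$ by $ny$. On $(-1,1)$, the profiles converge in $C^1$ to the constant $y$, the functions $E_n$ are bounded in $L^1$, and $\gamma_n\to0$ in $L^1$. Proposition 8 and Lemma 9 give a non-zero $J_y$-holomorphic cycle $T=u_*[\Sigma]$ in $(-1,1)\times M$.

By (15), $\iota_{\partial_t}V_n\to0$ in $L^1$. Since $V_n\wedge\omega_y=dt\wedge\iota_{\partial_t}V_n\wedge\omega_y$, it follows that $\int u^*\omega_y=0$. Lemma 10, applied to any component of $\Sigma$, gives a closed characteristic of $\omega_y$. ∎

### Proof of Corollary C

1. By Stokes' theorem, the helicities of the boundary components, with the boundary orientation, sum to $\int\Omega^2>0$. So some component satisfies (E), and Theorem A applies.
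2. This is Theorem B, since $H^2(S^3;\mathbb R)=0$.
3. Almost every value of $H$ is regular. Near each component of a regular level, $H$ is the projection of a product $I\times M$ to $I$. Apply Theorem B to countably many such products.
4. Let $X$ preserve the volume form $\mu$. Add a small closed form to $\iota_X\mu$ to obtain a nowhere-zero form $\omega$ with rational class, and choose a framing $\lambda$. The form $\omega+d(s\lambda)$ is symplectic for small $|s|$. By Theorem B there are arbitrarily small $s$ for which $\omega+s\,d\lambda$ has a closed characteristic. The field $Y$ defined by $\iota_Y\mu=\omega+s\,d\lambda$ preserves $\mu$, is close to $X$, and has a closed orbit. ∎
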